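# Determinantal equations and secant varieties: sharp limits for rank methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how far minors of matrices of linear forms can go as equations for secant varieties. For $n\times n\times n$ tensors we prove that they give no equation for border rank $2n-1$. The previous barrier was $6n-4$, and Koszul flattenings come within three of the new one. We also prove that ordinary flattenings are exactly optimal for cubical tensors of even order, and that the catalecticant is exactly optimal for forms of even degree. As an application, we find the limit of determinantal invariants for mixtures of the binary symmetric model in phylogenetics.

## 1. Introduction

The use of determinants to recognize sums of few points goes back to Sylvester's catalecticant. The construction makes sense for any variety. We work over $\mathbb C$ and write $X^{\{r\}}$ for the $r$-th secant variety of $X$.

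**Definition 1.1.** Let $X\subseteq\mathbb PV$ be a variety spanning $\mathbb PV$. A *rank method* is a nonzero linear map $M$ from $V$ to a space of matrices of any size. Let $\rho(M)$ be the largest rank of $M(x)$ for $x$ in the cone over $X$. The *reach* of rank methods on $X$ is
$$\nu(X)=\sup_M\ \max_{T\in V}\ \frac{\operatorname{rank}M(T)}{\rho(M)}.$$

Rank is subadditive, so the minors of $M$ of size $r\rho(M)+1$ vanish on $X^{\{r\}}$. We call them *determinantal equations*. A nonzero determinantal equation for $X^{\{r\}}$ exists exactly when $r<\nu(X)$.

These minors are the basic examples of the secant equations that Sidman and Sullivant [SS] obtain by prolongation. They include flattenings, catalecticants, Strassen's equations [St], and the Koszul and Young flattenings of Landsberg and Ottaviani [LO1, LO2]. They underlie most known lower bounds on border rank.

Write $\nu(n_1,\dots,n_d)$ for the reach on the Segre variety of rank one tensors in $\mathbb C^{n_1}\otimes\cdots\otimes\mathbb C^{n_d}$. For $n\times n\times n$ tensors, Koszul flattenings give nonzero equations for $r\le 2n-3$ when $n$ is even [L], and for $r\le 2n-4$ when $n$ is odd [DeM].

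In the other direction, Efremenko, Garg, Oliveira and Wigderson [EGOW] proved that $\nu(n,n,n)\le 8n$, and that the reach for order $d$ is at most $2^dn^{\lfloor d/2\rfloor}$. The first bound was lowered to $6n+4$ in [GMOW]. The best bound known to us is $6n-4$. It holds because determinantal equations vanish on cactus varieties, which fill the ambient space early [BB, BR, Ga, Bu]. This left room for a rank method three times as strong as any in use. Our first theorem shows that there is none.

**Theorem 1.2.** *If $2\le a\le b\le c$, then*
$$\nu(a,b,c)\ \le\ \frac{a}{a+1}\Big(b+c+\frac{c-b}{c+1}\Big)\ <\ b+c .$$
*The first inequality is an equality when $a$ is odd and $b=c$ is a multiple of $(a+1)/2$. In particular $\nu(n,n,n)\le 2n^2/(n+1)$, and there is no nonzero determinantal equation for $n\times n\times n$ tensors of border rank at most $2n-1$.*

Thus $\nu(n,n,n)=2n-O(1)$. No rank method can certify the bound $2.02n$ for the explicit tensors of Landsberg and Michałek [LM]. None can prove that $m\times m$ matrix multiplication has border rank at least $2m^2$. Kothari, Moitra and Wein [KMW] decompose generic tensors of rank up to $(1-\varepsilon)(b+c)$ with Koszul flattenings, and they prove that a restricted class of flattenings cannot pass $b+c$. Theorem 1.2 removes the restriction.

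There is a similar statement for any number of factors.

**Theorem 1.3.** *Let $n_1,\dots,n_d\ge2$, and let $p\times q$, with $p\le q$, be the size of the most nearly square flattening of an $n_1\times\cdots\times n_d$ tensor. Then*

1. *$p\le\nu(n_1,\dots,n_d)\le\sqrt{pq}$;*
2. *if $\sum_i n_i^{-2}\le1$, then $\nu(n_1,\dots,n_d)\le 2pq/(p+q)<2p$.*

*For $d$ factors of dimension $n$, the reach is exactly $n^{d/2}$ if $d$ is even. If $3\le d=2k+1\le n^2$, it lies between $2(n-2)n^{k-1}$ and $2n^{k+1}/(n+1)$.*

Part (1) applies even to binary tensors, where the bound of [EGOW] exceeds the dimension of the ambient space. Its proof also works for homogeneous varieties.

**Theorem 1.4.** *Let $X_\lambda\subseteq\mathbb PV_\lambda$ be the closed orbit in the irreducible representation of highest weight $\lambda$ of a simply connected semisimple group. Let $\delta$ be half the sum of the positive roots. Then*
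$$\nu(X_\lambda)\le\prod_{\alpha>0}\frac{(\lambda/2+\delta,\alpha)}{(\delta,\alpha)}.$$
*If $\lambda=2\mu$ for a dominant integral weight $\mu$, then $\nu(X_\lambda)=\dim V_\mu$. In particular, for forms of degree $2k$ in $n$ variables the reach is $\binom{n+k-1}{k}$, the size of the middle catalecticant.*

Our proofs do not use finite schemes. We first put $M$ in a balanced position with respect to Hermitian metrics, following Kempf and Ness [KN] and Gurvits [Gu]. We then estimate the rank of $M$ at a random point of $X$. Scaling as a preparation for rank estimates was used by Forster [Fo] and in [BDWY]. The estimates themselves borrow three ideas from quantum information theory: uncertainty relations for unbiased bases [BCCRR], positivity of weight enumerators [SL, R], and the bound on optimal cloning [W]. We prove everything that we need from that subject.

The theorems concern matrices that depend linearly on $T$. They do not limit nonlinear constructions such as those of Doležálek and Michałek [DoM], and we prove nothing in positive characteristic. For $n\times n\times n$ tensors we do not decide the case $r=2n-2$, nor the case $r=2n-3$ for odd $n$.

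Section 2 gives the examples that show sharpness and describes the balanced position. Section 3 contains the rank estimates, and Section 4 deduces the three theorems from them. In Section 5 we turn to the phylogenetic mixtures studied in [SS].

## Notations and Conventions

Vector spaces are finite dimensional and carry Hermitian inner products. We put $N=\dim V$ and fix an orthonormal basis $e_1,\dots,e_N$ of $V$. When $V$ is a tensor product, this is a product basis. For a rank method $M$ we write $M_j=M(e_j)$.

A star denotes the conjugate transpose, $\|\cdot\|$ is the operator norm, and $\|A\|_2^2=\operatorname{tr}AA^*$. We write $\mathbb E$ for expectation, $[d]$ for $\{1,\dots,d\}$, and $S^c$ for the complement of $S$ in $[d]$.

The results hold over every algebraically closed field of characteristic zero, since any given $M$ and $T$ are defined over a subfield that embeds in $\mathbb C$.

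## 2. Rank Methods: Examples and Normal Forms

In this section we relate rank methods to prolongations and recall the standard constructions. We then reduce upper bounds on $\nu(X)$ to a special class of matrices.

### 2.1. Minors and prolongations

Let $\rho=\rho(M)$, and let $A\subseteq I(X)_{\rho+1}$ be the span of the $(\rho+1)$-minors of $M$. A partial derivative of a $k$-minor of $M$ is a linear combination of $(k-1)$-minors. So the $(r\rho+1)$-minors lie in the prolongation $A^{((r-1)\rho)}$, the space of forms whose derivatives of order $(r-1)\rho$ belong to $A$. This is the space of secant equations in [SS, Theorem 4.1].

**Example 2.1** (Flattenings and catalecticants). Splitting the factors of a tensor product into two groups turns a tensor into a matrix. This rank method has $\rho=1$, so $\nu(n_1,\dots,n_d)\ge p$ in the notation of Theorem 1.3.

Similarly, the inclusion $V_{2\mu}\subseteq V_\mu\otimes V_\mu$ sends the cone over $X_{2\mu}$ to the matrices $v\otimes v$ with $v$ in the cone over $X_\mu$. That cone contains a basis of $V_\mu$, and the sum of the corresponding matrices is invertible. Hence $\nu(X_{2\mu})\ge\dim V_\mu$. ∎

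### 2.2. Koszul flattenings

The next bound is essentially known [St, LO2, L, KMW]. We include a proof so that the sharpness of our theorems can be checked here.

**Proposition 2.2.** *Let $t,u,v$ be positive integers with $u+v-1\le a$, $tu\le b$ and $tv\le c$. Then $\nu(a,b,c)\ge t(u+v-1)$.*

*Proof.* Call the three factors $A,B,C$. After projecting each onto a subspace, we may assume that the three inequalities are equalities. Put $k=v-1$, so that $a-k=u$. Define
$$M(\alpha\otimes\beta\otimes\gamma):\ \textstyle\bigwedge^kA\otimes B^*\to\bigwedge^{k+1}A\otimes C,\qquad \eta\otimes\xi\mapsto\xi(\beta)\,(\alpha\wedge\eta)\otimes\gamma,$$
where $B^*$ is the dual space. Then $\rho(M)=\binom{a-1}{k}$.

Suppose first that $t=1$. Let $T=\sum_{i=1}^a\alpha_i\otimes\beta_i\otimes\gamma_i$, where the $\alpha_i$ form a basis of $A$, any $u$ of the $\beta_i$ form a basis of $B$, and any $v$ of the $\gamma_i$ form a basis of $C$. Write $\alpha_I$ for the wedge product of the $\alpha_i$ with $i\in I$. Consider the space with a basis $[I,i]$ indexed by $k$-subsets $I\subseteq[a]$ and elements $i\notin I$. The map $M(T)$ factors through this space as
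$$\alpha_I\otimes\xi\mapsto\sum_{i\notin I}\xi(\beta_i)[I,i],\qquad [I,i]\mapsto\pm\,\alpha_{I\cup\{i\}}\otimes\gamma_i .$$
The first map has one invertible $u\times u$ block for each $I$. The second has one invertible $v\times v$ block for each $(k+1)$-subset. Hence $M(T)$ has rank $u\binom ak=a\binom{a-1}k$.

For general $t$, add $t$ copies of this tensor that share $A$ and use complementary summands of $B$ and of $C$. The ranks add, giving the ratio $ta$. ∎

For example, $t=2$ and $u=v=\lfloor n/2\rfloor$ give $\nu(n,n,n)\ge2n-2$ for even $n$, and $\nu(n,n,n)\ge 2n-4$ for odd $n$.

### 2.3. Balanced matrices

**Definition 2.3.** A rank method with values in $D\times D$ matrices is *balanced of size $D$* if
$$\sum_jM_jM_j^*=\sum_jM_j^*M_j=\mathrm{Id}.$$

The following is the operator scaling argument of [KN, Gu].

**Lemma 2.4.** *Let $M$ be a rank method, and suppose that $\operatorname{rank}M(T)=D>0$ for some $T$. Then there is a balanced rank method $M'$ of size $D$ with $\operatorname{rank}M'(x)\le\operatorname{rank}M(x)$ for every $x\in V$.*

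*Proof.* Passing to a submatrix, assume that $M$ is $D\times D$ and $\det M(T)\ne0$. The group $SL_D\times SL_D$ acts by left and right multiplication. Choose $M'$ in the Euclidean closure of the orbit of $M$ so as to minimize $\sum_j\|M'_j\|_2^2$. Ranks cannot increase in a limit. Also $M'\neq0$, because $\det M'(T)=\det M(T)$.

For a traceless Hermitian matrix $H$, the function $\sum_j\|e^{tH}M'_j\|_2^2$ has a minimum at $t=0$. Therefore $\operatorname{tr}(H\sum_jM'_jM_j'^*)=0$, so $\sum_jM'_jM_j'^*$ is scalar. Right multiplication shows that $\sum_jM_j'^*M'_j$ is scalar as well. The two matrices have the same positive trace, so a multiple of $M'$ is balanced. ∎

To bound $\nu(X)$, it is thus enough to bound $D/\rho$ whenever a balanced $M$ of size $D$ has rank at most $\rho$ on $X$.

## 3. Estimating Ranks

We give two ways to show that a balanced matrix has large rank somewhere on $X$. The first compares two independent random points. The second uses a fourth moment at one point.

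### 3.1. An uncertainty principle

**Proposition 3.1.** *Let $x,z$ be independent random unit vectors in $V$ with $\mathbb E\,xx^*=\mathbb E\,zz^*=\mathrm{Id}/N$. Suppose that a measurable function $\omega(x,z)$ with $|\omega|\le1$ satisfies*
$$\mathbb E\big[\omega(x,z)\,xz^*\big]=\kappa\,\mathrm{Id}/N$$
*for some $\kappa>0$. If $M(x)$ and $M(z)$ always have rank at most $\rho$, then $\operatorname{rank}M(T)\le\rho/\kappa$ for all $T\in V$.*

*Proof.* By Lemma 2.4, we may assume that $M$ is balanced of size $D$ and bound $D$. The hypotheses give
$$\mathbb E\,M(x)^*M(x)=\mathbb E\,M(z)M(z)^*=\frac{\mathrm{Id}}N,\qquad \mathbb E\big[\omega\operatorname{tr}M(x)M(z)^*\big]=\frac\kappa N\sum_j\|M_j\|_2^2=\frac{\kappa D}N .$$
Let $\Pi_x$ be the orthogonal projection onto the image of $M(x)$. Let $\Pi'_z$ be the orthogonal projection onto the image of $M(z)^*$. Then
$$\operatorname{tr}M(x)M(z)^*=\operatorname{tr}\big(M(x)\Pi'_z\big)\big(\Pi_xM(z)\big)^* .$$
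Averaging over $x$ with $z$ fixed shows that
$$\mathbb E\|M(x)\Pi'_z\|_2^2=\mathbb E\operatorname{tr}\Pi'_z/N\le\rho/N.$$
In the same way $\mathbb E\|\Pi_xM(z)\|_2^2\le\rho/N$. The Cauchy–Schwarz inequality now gives
$$\kappa D/N\le\mathbb E\,|\operatorname{tr}M(x)M(z)^*|\le\rho/N.\qquad∎$$

Two orthonormal bases of $V$ are *unbiased* if $|x^*z|=N^{-1/2}$ for every $x$ in the first and $z$ in the second. The next statement is an analogue for ranks of the uncertainty relation in [BCCRR].

**Corollary 3.2.** *If $M$ has rank at most $\rho$ on every vector of two unbiased bases, then $\operatorname{rank}M(T)\le\rho\sqrt N$ for all $T$.*

*Proof.* Draw $x$ and $z$ uniformly from the two bases, and let $\omega=\sqrt N\,x^*z$. Then $\mathbb E[\omega\,xz^*]=\sqrt N\,\mathbb E[xx^*]\,\mathbb E[zz^*]=N^{-3/2}\,\mathrm{Id}$, so $\kappa=N^{-1/2}$. ∎

### 3.2. Fourth moments

In this subsection $V=V_1\otimes\cdots\otimes V_d$ with $\dim V_i=n_i\ge2$, and $M$ is balanced of size $D$. Regard $D\times D$ matrices as elements of $P\otimes Q$, where $P=Q=\mathbb C^D$, and put
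$$\psi=\sum_jM_j\otimes e_j\in P\otimes Q\otimes V_1\otimes\cdots\otimes V_d .$$

For $S\subseteq[d]$, let $\psi_{PS}$ be the partial trace of $\psi\psi^*$ over all factors other than $P$ and the $V_i$ with $i\in S$. Define $\psi_{QS}$ in the same way. These operators are positive semidefinite. Balance says that $\psi_{P\emptyset}$ and $\psi_{Q\emptyset}$ are identity matrices, so $\psi^*\psi=D$.

The operators $\psi_{PS}$ and $\psi_{QS^c}$ have the same nonzero eigenvalues, namely the squared nonzero singular values of one flattening of $\psi$. We set
$$u_S=\frac1D\operatorname{tr}\psi_{PS}^2=\frac1D\operatorname{tr}\psi_{QS^c}^2,\qquad\text{so that}\quad u_\emptyset=u_{[d]}=1. \tag{1}$$

We collect these numbers into a linear functional. Consider real functions of a subset $I\subseteq[d]$, and define
$$F_i(I)=\begin{cases}n_i,& i\in I,\\ 1/n_i,& i\notin I,\end{cases}\qquad F_S=\prod_{i\in S}F_i,\qquad y(I)=\prod_{i\in I}n_i .$$
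Since $n_i\ne1/n_i$, the $2^d$ functions $F_S$ form a basis. Let $\ell$ be the linear functional with $\ell(F_S)=u_S$. Comparing one factor at a time gives
$$y=\prod_i\frac{n_i(1+F_i)}{n_i+1},\qquad y^2=NF_{[d]} . \tag{2}$$
In particular,
$$\ell(1)=1,\qquad \ell(y^2)=N. \tag{3}$$

**Proposition 3.3.** *If $M$ has rank at most $\rho$ on rank one tensors, then $D/\rho\le\ell(y)$.*

*Proof.* Let $v=v_1\otimes\cdots\otimes v_d$, where the $v_i\in V_i$ are independent uniformly random unit vectors. Put $R=\psi_{P[d]}=\sum_{j,k}M_jM_k^*\otimes e_je_k^*$ and
$$H=(\mathrm{Id}\otimes v^*)R(\mathrm{Id}\otimes v)=M(\bar v)M(\bar v)^* .$$
The matrix $H$ is positive semidefinite of rank at most $\rho$, so $(\operatorname{tr}H)^2\le\rho\operatorname{tr}H^2$. Since $\mathbb E\operatorname{tr}H=D/N$, we get
$$(D/N)^2\le\rho\ \mathbb E\operatorname{tr}H^2 . \tag{4}$$

Let $\sigma_P$ and $\sigma_i$ exchange the two factors of $P\otimes P$ and of $V_i\otimes V_i$. By Schur's lemma on the symmetric square,
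$$\mathbb E\,(v_iv_i^*)^{\otimes2}=\frac{\mathrm{Id}+\sigma_i}{n_i(n_i+1)}.$$
We have $\operatorname{tr}H^2=\operatorname{tr}(H\otimes H)\sigma_P$, and likewise $\operatorname{tr}\psi_{PS}^2=\operatorname{tr}\big[(R\otimes R)\,\sigma_P\prod_{i\in S}\sigma_i\big]$. Hence
$$\mathbb E\operatorname{tr}H^2=\operatorname{tr}\Big[(R\otimes R)\,\sigma_P\prod_i\frac{\mathrm{Id}+\sigma_i}{n_i(n_i+1)}\Big]=\frac{D\sum_Su_S}{\prod_in_i(n_i+1)}=\frac{D\,\ell(y)}{N^2},$$
where the last step uses (2). Substitute this into (4). ∎

If $\ell$ were an expectation, (3) would bound $\ell(y)$ at once. We have only a weaker positivity property, but it is enough. Let $\chi_J(I)$ be $1$ if $I\supseteq J$ and $0$ otherwise. For a function $h$, put
$$h^\dagger(I)=\frac{y(I)^2}{N}\,h(I^c).$$
The next lemma is the nonnegativity of the Shor–Laflamme enumerators [SL, R], written in our notation.

**Lemma 3.4.** *If $h$ is a nonnegative linear combination of the functions $\chi_J$, then $\ell(h)\ge0$ and $\ell(h^\dagger)\ge0$.*

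*Proof.* On operators on $P\otimes V$, let $\tau_i$ be the map that takes the partial trace over $V_i$ and then tensors with the identity of $V_i$. The maps $\tau_i/n_i$ are commuting orthogonal projections for the trace inner product. With $R=\psi_{P[d]}$ as before,
$$\Big\langle R,\ \prod_{i\notin S}\tau_i\,R\Big\rangle=\operatorname{tr}\psi_{PS}^2=Du_S.$$
Now $\chi_J=\prod_{i\in J}(n_iF_i-1)/(n_i^2-1)$. Expanding the product gives
$$D\,\ell(\chi_J)\prod_{i\in J}(n_i^2-1)=\Big\langle R,\ \prod_{i\in J}(n_i-\tau_i)\prod_{i\notin J}\tau_i\ R\Big\rangle .$$
The map applied to $R$ on the right is a positive multiple of an orthogonal projection. Thus $\ell(\chi_J)\ge0$.

Since $F_i(I^c)=1/F_i(I)$, equation (2) gives $F_S^\dagger=F_{S^c}$. By (1), the functional $h\mapsto\ell(h^\dagger)$ is the one obtained from $\ell$ by exchanging $P$ and $Q$. The same argument applies to it. ∎

For three factors of unequal dimensions we need one more inequality. It is a version of the cloning bound [W].

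**Lemma 3.5.** *For each $i$ we have $u_{\{i\}}+u_{\{i\}^c}\le n_i+1$.*

*Proof.* Put $n=n_i$, and let $f_1,\dots,f_n$ be an orthonormal basis of $V_i$. Factor $\psi_{P\{i\}}=YY^*$ and $\psi_{Q\{i\}}=ZZ^*$. Write $Y=\sum_kY_k\otimes f_k$ and $Z=\sum_kZ_k\otimes f_k$, where $Y_k:E\to P$ and $Z_k:G\to Q$ for auxiliary spaces $E$ and $G$. Taking the trace over $V_i$ gives
$$\sum_kY_kY_k^*=\mathrm{Id}_P,\qquad\sum_kZ_kZ_k^*=\mathrm{Id}_Q . \tag{5}$$

Tensoring with identities, regard $Y$ and $Z$ as maps from $E\otimes Q$ and $P\otimes G$ to $P\otimes Q\otimes V_i$. Each $Y_k$ and $Z_k$ has norm at most $1$, so $\|Y^*Y\|\le n$ and $\|Z^*Z\|\le n$. The operator $Y^*Z=\sum_kY_k^*\otimes Z_k$ is the product of the block row $(\mathrm{Id}_E\otimes Z_k)_k$ and the block column $(Y_k^*\otimes\mathrm{Id}_G)_k$. Both have norm $1$ by (5). It follows that
$$\|YY^*+ZZ^*\|=\left\|\begin{pmatrix}Y^*Y&Y^*Z\\Z^*Y&Z^*Z\end{pmatrix}\right\|\le n+1 .$$
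Extend $YY^*+ZZ^*$ by the identity on the remaining factors. By (1),
$$D(u_{\{i\}}+u_{\{i\}^c})=\psi^*(YY^*+ZZ^*)\psi\le(n+1)D.\qquad∎$$

## 4. Rank Methods and Secant Varieties

We now prove the theorems of the introduction. To apply Proposition 3.3, we choose a quadratic polynomial in $y$ and bound its value under $\ell$ from below. By (3), this gives an upper bound on $\ell(y)$.

*Proof of Theorem 1.3.* Here $pq=N$, and $p$ is the largest value of $y$ that does not exceed $\sqrt N$.

(1) The lower bound is Example 2.1. In each factor, the standard basis and the normalized discrete Fourier basis are unbiased. Their tensor products are unbiased bases of $V$ consisting of rank one tensors. Corollary 3.2 gives the upper bound.

(2) Taking complements shows that every value of $y$ is at most $p$ or at least $q$. Put $f=(y-p)(y-q)$. Let $h(I)=f(I)$ when $y(I)\ge q$, and let $h(I)=0$ otherwise. Then $h\ge0$. We have
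$$f^\dagger=\frac{(N-py)(N-qy)}{N}=f ,$$
and therefore $f=h+h^\dagger$.

We claim that $h(I)\ge n_i^2\,h(I\setminus\{i\})$ for $i\in I$. This is clear if the right side is zero. Otherwise $s=y(I\setminus\{i\})\ge q\ge p$, and
$$h(I)=(n_is-p)(n_is-q)\ge n_i^2(s-p)(s-q).$$

Write $h=\sum_Jm_J\chi_J$, so that $h(I)=\sum_{J\subseteq I}m_J$. We show that $m_I\ge0$ by induction on $|I|$. Every proper subset of $I$ lies in some $I\setminus\{i\}$, so the induction hypothesis and the claim give
$$m_I=h(I)-\sum_{J\subsetneq I}m_J\ \ge\ h(I)-\sum_{i\in I}h(I\setminus\{i\})\ \ge\ h(I)\Big(1-\sum_{i\in I}n_i^{-2}\Big)\ \ge\ 0 .$$
By Lemma 3.4 and (3),
$$0\le\ell(f)=2pq-(p+q)\,\ell(y).$$
Part (2) follows from Lemma 2.4 and Proposition 3.3.

Finally, let all $n_i$ equal $n$. If $d$ is even then $p=q=n^{d/2}$. If $d=2k+1$ then $p=n^k$ and $q=n^{k+1}$, which gives the stated upper bound. For the lower bound, group the factors into the format $n\times n^k\times n^k$. Rank one tensors remain of rank one, so Proposition 2.2 applies with $u=v=\lfloor n/2\rfloor$ and $t=2n^{k-1}$. ∎

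*Proof of Theorem 1.2.* Let $(n_1,n_2,n_3)=(a,b,c)$, and put
$$f=(y-c)(y-ac),\qquad g=\frac{ac(c-b)}{c^2-1}\,(c-F_3)(c-F_1F_2).$$
By Lemma 3.5,
$$\ell\big((c-F_3)(c-F_1F_2)\big)=c^2+1-c\,(u_{\{3\}}+u_{\{1,2\}})\ge1-c .$$
Hence $\ell(g)\ge-ac(c-b)/(c+1)$.

The function $g$ vanishes when $3\in I$, and it equals $a(c-b)(c-F_1F_2)$ when $3\notin I$. Set
$$\alpha=c^2(b-1)(b-a),\qquad\beta=ac^2(b-1)(ab-1),$$
so that $0\le\alpha\le\beta$. Direct evaluation gives the following table.

| $I$ | $f$ | $g$ | $f-g$ |
|---|---|---|---|
| $\emptyset$ | $(c-1)(ac-1)$ | $(c-b)(ac-1/b)$ | $\beta/(abc)$ |
| $\{1\}$ | $a(c-a)(c-1)$ | $a(c-b)(c-a/b)$ | $\alpha a/(bc)$ |
| $\{2\}$ | $(c-b)(ac-b)$ | $(c-b)(ac-b)$ | $0$ |
| $\{1,2\}$ | $a(c-b)(c-ab)$ | $a(c-b)(c-ab)$ | $0$ |
| $\{3\}$ or $\{1,3\}$ | $0$ | $0$ | $0$ |
| $\{2,3\}$ | $\alpha$ | $0$ | $\alpha$ |
| $\{1,2,3\}$ | $\beta$ | $0$ | $\beta$ |

Thus $f-g=h+h^\dagger$ for $h=\alpha\chi_{\{2,3\}}+(\beta-\alpha)\chi_{\{1,2,3\}}$. Lemma 3.4 gives $\ell(f)\ge\ell(g)$. By (3), this implies
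$$ac(b+c)-c(a+1)\,\ell(y)\ \ge\ -\frac{ac(c-b)}{c+1}.$$
Solving for $\ell(y)$ and applying Lemma 2.4 and Proposition 3.3 proves the first inequality. The second holds because $(c-b)/(c+1)<1$ and $a\le b+c$.

If $a$ is odd and $b=c=t(a+1)/2$, then Proposition 2.2 with $u=v=(a+1)/2$ gives $\nu(a,b,c)\ge ta=2ab/(a+1)$. This is the asserted equality. The last statement follows from $2n^2/(n+1)\le 2n-1$. ∎

*Remark.* Theorem 1.2 is asymptotically sharp when $a\to\infty$ with $c/b$ bounded. Take $t=\lceil(b+c)/\sqrt a\,\rceil$, $u=\lfloor b/t\rfloor$ and $v=\lfloor c/t\rfloor$ in Proposition 2.2. This gives $\nu(a,b,c)\ge b+c-3t=(1-o(1))(b+c)$.

*Proof of Theorem 1.4.* Let $K$ be a maximal compact subgroup, and give $V=V_\lambda$ a $K$-invariant inner product. Let $v$ be a unit highest weight vector. Take $x=gv$ and $z=g'v$, where $g,g'\in K$ are independent and Haar distributed. Put $\omega=x^*z/|x^*z|$, with $\omega=0$ when $x^*z=0$.

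The operators $\mathbb E\,xx^*$ and $\mathbb E[\omega\,xz^*]$ commute with $K$, so they are scalar. Their traces are $1$ and $\mathbb E|x^*z|$. Proposition 3.1 therefore gives
$$\nu(X_\lambda)\le1/\mathbb E|x^*z| .$$

It remains to compute this expectation. Let $c_\alpha=(\lambda,\alpha)/(\delta,\alpha)\ge0$. For an integer $s\ge0$, the vector $v^{\otimes s}$ generates a copy of $V_{s\lambda}$. Schur orthogonality and Weyl's dimension formula give
$$\mathbb E|x^*z|^{2s}=\frac1{\dim V_{s\lambda}}=\prod_{\alpha>0}\frac1{1+sc_\alpha}. \tag{6}$$
For every real $s\ge0$, the last product is the $s$-th moment of $\prod_\alpha U_\alpha^{c_\alpha}$, where the $U_\alpha$ are independent and uniform on $[0,1]$. A distribution on $[0,1]$ is determined by its integer moments. So $|x^*z|^2$ is distributed as this product, and the outer terms of (6) agree at $s=1/2$. This proves the inequality.

If $\lambda=2\mu$, the bound equals $\dim V_\mu$, and Example 2.1 shows that it is attained. ∎

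**Example 4.1** (Ternary forms). Let $X$ be the Veronese embedding of $\mathbb P^2$ of degree $e$. Theorem 1.4 gives
$$\nu(X)\le\Big(1+\frac e2\Big)\Big(1+\frac e4\Big)=\frac{(e+2)(e+4)}8 .$$
Counting parameters shows that $X^{\{r\}}$ is a proper subvariety for $r<(e+1)(e+2)/6$. So for large $e$, about a quarter of these secant varieties have no nonzero determinantal equation. This already happens for $e=9$ and $r=18$.

Every finite subscheme of $\mathbb P^2$ is smoothable [Fg], so here the secant and cactus varieties coincide. Hence determinantal equations can stop well before the cactus varieties fill the ambient space. ∎

## 5. Application to the Binary Symmetric Model

In algebraic statistics, secant varieties describe mixture models, and their equations are the invariants of those models. We now bound the determinantal invariants of the model treated in [SS, Section 5].

Let $\mathcal T$ be a trivalent tree with $n\ge4$ leaves. The space $V$ has Fourier coordinates $q_{\mathbf i}$, indexed by the group $\Gamma$ of strings $\mathbf i\in(\mathbb Z/2\mathbb Z)^n$ with sum zero. Thus $N=2^{n-1}$. Each string gives an edge $e$ the label $\mathbf i(e)$, the sum of its entries on one side of $e$. The cone over the model variety $X_{\mathcal T}$ is the closure of the set of points
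$$q_{\mathbf i}=\prod_e\theta_e(\mathbf i(e)),$$
where the $\theta_e:\mathbb Z/2\mathbb Z\to\mathbb C$ are arbitrary [StS]. There are $2n-3$ edges, so this cone has dimension at most $2n-2$.

**Theorem 5.1.** *For every trivalent tree $\mathcal T$ with $n$ leaves,*
$$\frac{2^{\lfloor n/2\rfloor-1}}{n}\ \le\ \nu(X_{\mathcal T})\ \le\ 2^{(n-1)/2}.$$

*Proof.* Fix $\mathbf j\in\Gamma$, and let each $\theta_e$ be the indicator function of $\mathbf j(e)$. The resulting point is the coordinate vector indexed by $\mathbf j$.

Next fix $\mathbf s\in(\mathbb Z/2\mathbb Z)^n$. Put $\theta_e(g)=(-1)^{s_kg}$ on the edge at leaf $k$, and $\theta_e=1$ on the internal edges. The resulting point is the character $\mathbf i\mapsto(-1)^{\mathbf s\cdot\mathbf i}$, and every character of $\Gamma$ arises in this way.

The coordinate vectors and the normalized characters are unbiased bases. Corollary 3.2 gives the upper bound.

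For the lower bound, root $\mathcal T$ at the midpoint of an edge. We mark $\lfloor n/2\rfloor$ leaves in stages. Suppose that $k>0$ more must be marked. Descend from the root, always to a child with the most unmarked leaves below it, until at most $k$ unmarked leaves lie below. More than $k/2$ of them do. Mark them, and cut the edge just traversed.

Each stage more than halves $k$, so at most $\log_2n$ edges are cut. The marked set $S$ consists exactly of the leaves that lie below a cut edge.

Let $M(q)$ be the matrix $(q_{\mathbf i})$ with rows indexed by the even strings $\mathbf i_S$ and columns indexed by the even strings $\mathbf i_{S^c}$. Its entries are distinct coordinates, so its maximal rank is $2^{\lfloor n/2\rfloor-1}$.

On the model, $q_{\mathbf i}$ is the sum of $\prod_e\theta_e(g_e)$ over the edge labelings $g$ that extend $\mathbf i$ and have even sum at each internal vertex, since exactly one such labeling exists. Once the labels of the cut edges are fixed, this sum is a function of $\mathbf i_S$ times a function of $\mathbf i_{S^c}$. The cut edges have at most $n$ labelings, so $\rho(M)\le n$. ∎

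**Example 5.2** (Caterpillars). In a caterpillar tree, a single edge separates $\lfloor n/2\rfloor$ leaves from the rest. The corresponding matrix $M$ has rank one on the model. Hence $\nu(X_{\mathcal T})\ge2^{\lfloor n/2\rfloor-1}$, within a factor of two of the upper bound. For six leaves, $M$ is one of the two $4\times4$ matrices whose minors were found in [SS] to span the first two prolongations. ∎

The upper bound also applies when the classes of a mixture evolve on different trees. If $M$ has rank at most $\rho_i$ on $X_{\mathcal T_i}$, then its minors of size $\rho_1+\cdots+\rho_r+1$ vanish on the join of $X_{\mathcal T_1},\dots,X_{\mathcal T_r}$.

**Corollary 5.3.** *Let $\mathcal T_1,\dots,\mathcal T_r$ be trivalent trees on the same $n$ leaves, and suppose that*
$$2^{(n-1)/2}\le r<\frac{2^{n-1}}{2n-2}.$$
*Then their mixture model has nonzero polynomial invariants. However, for every rank method $M$, all the minors just described are identically zero.*

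*Proof.* The cone over the join has dimension at most $r(2n-2)<N$, so its ideal is nonzero. The two unbiased bases in the proof of Theorem 5.1 lie on the cone over every $X_{\mathcal T_i}$. By Corollary 3.2, every value of $M$ has rank at most $\sqrt N\min_i\rho_i\le\sum_i\rho_i$. ∎

*Remark.* For $n=20$ the corollary covers $725\le r\le13797$. We do not know whether prolongations of the quadrics of $X_{\mathcal T}$ can supply invariants in this range.
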